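# Domino and Lozenge Tilings with Sparse Holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count domino tilings and lozenge tilings in which cells may stay uncovered, each uncovered cell having weight $z$. This is the monomer–dimer problem. We prove that on both lattices the free energy equals $f(0)+(A+o(1))z^{8/7}$ as $z\to0$, which confirms the exponent predicted by Gaunt in 1969. Both amplitudes $A$ are explicit multiples of the pressure of the same two-dimensional Coulomb gas, and their ratio is $12^{1/14}$. We deduce asymptotic formulas for the number of tilings with a small density of holes and for the zeros of the matching polynomial.

## 1. Introduction

Two unit triangles of the triangular lattice with a common side form a *lozenge*. The lozenge tilings of the hexagon $H_{a,b,c}$ with sides $a,b,c,a,b,c$ encode the plane partitions in an $a\times b\times c$ box. MacMahon [25] showed that their number is
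$$\prod_{i=1}^a\prod_{j=1}^b\prod_{k=1}^c\frac{i+j+k-1}{i+j+k-2}.\tag{1.1}$$

On the square lattice, two unit squares with a common side form a *domino*. Elkies, Kuperberg, Larsen and Propp [12] proved that the Aztec diamond $\mathcal{AD}_n$ has $2^{n(n+1)/2}$ domino tilings.

Lai [22] connected these two results. He glued two Aztec rectangles along a side and found that the resulting region has a power of $2$ times (1.1) domino tilings. Exact formulas for other special regions continue to appear on both lattices [4, 23].

These results concern tilings that cover every cell. Suppose now that any cell may be left uncovered, and give each such *hole* the weight $z>0$. This is the *monomer–dimer problem*. It has no known exact solution on either lattice, and on general planar graphs it is #P-complete [20]. Heilmann and Lieb [19] proved that the free energy is analytic for $z>0$, so the only critical point is $z=0$.

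Much is known about a fixed number of holes. Fisher and Stephenson [13] and Hartwig [18] found that two holes at distance $r$ have correlation of order $r^{-1/2}$. Ciucu [7] and Dubédat [11] showed that several holes interact like electric charges.

Much less is known about a positive density $p(z)$ of holes. From series expansions, Gaunt [16] predicted that on the square lattice $z^{-2}$ diverges like $p^{-7/4}$, so that $p(z)$ has order $z^{8/7}$. The best bounds we know of are $cz^2\le p(z)\le Cz$. The lower one follows from [19], and the upper one is due to Csikvári [8]. The analogous exponent for the critical Ising model in a magnetic field was established, up to constants, by Camia, Garban and Newman [6].

We prove Gaunt's prediction, with the leading constant, for both dominoes and lozenges (Theorem 2.1). The connection between the two kinds of tilings thus survives in a regime where no product formula is available: the two free energies have the same singularity, up to an explicit algebraic factor.

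## 2. Free energy, the Coulomb gas, and the statement of the main result

A *cell* is a unit square or a unit triangle. We color the cells black and white so that neighbors differ, and we identify a region or a torus $G$ with its dual graph. Let $|G|$ be its number of cells. Define
$$\mathrm M(G;z)=\sum z^{\#\text{holes}},\qquad \mathrm M(G)=\mathrm M(G;0),$$
where the sum runs over all partial tilings of $G$, that is, over all matchings.

Deleting an edge divides $\mathrm M(G;z)$ by a number between $1$ and $1+z^{-2}$. Hence for $z>0$ the *free energy*
$$f(z)=\lim_{n\to\infty}|G_n|^{-1}\log \mathrm M(G_n;z)$$
exists and does not depend on the shape of $G_n$ [17]. One may take Aztec diamonds, hexagons $H_{n,n,n}$, or large tori. We write $f_\square$ for dominoes and $f_\triangle$ for lozenges. We also put
$$f_\square(0)=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\log\Big(2\cos\frac\theta2\Big)d\theta,\qquad f_\triangle(0)=\frac1{4\pi}\int_{-2\pi/3}^{2\pi/3}\log\Big(2\cos\frac\theta2\Big)d\theta .$$
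These are the classical entropies $0.2915\ldots$ and $0.1615\ldots$ of tilings of a torus without holes.

Next we define the Coulomb gas. Let $\Lambda\subset\mathbb C$ be a lattice of covolume $|\Lambda|$. Let $D_\Lambda$ be the $\Lambda$-periodic function with $\Delta\log D_\Lambda=-2\pi/|\Lambda|$ off $\Lambda$ and $D_\Lambda(w)\sim|w|$ at $0$. Put
$$\Theta_\Lambda(u)=\sum_{m\in\Lambda}e^{-\pi|u+m|^2/(2|\Lambda|)}.$$
For points $w_1,\dots,w_{2n}$ with charges $\epsilon_j=\pm1$ of sum zero, define
$$B_\Lambda(w,\epsilon)=\frac{\Theta_\Lambda(\sum_j\epsilon_jw_j)}{\Theta_\Lambda(0)}\prod_{i<j}D_\Lambda(w_i-w_j)^{\epsilon_i\epsilon_j/2},\qquad 
\Xi_\Lambda=\sum_{n\ge0}\frac1{n!^2}\int_{(\mathbb C/\Lambda)^{2n}}B_\Lambda(w,\epsilon)\,dw .$$
In the integral, $\epsilon$ is any fixed list of $n$ positive and $n$ negative charges. Thus $\Xi_\Lambda$ is the partition function of a neutral Coulomb gas on the torus (compare [15]). Finally, let
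$$\gamma=\lim_{N\to\infty}N^{-1/4}\prod_{m=1}^N\frac{m!\,(m-1)!}{\Gamma(m+\frac12)^2}=1.143\ldots$$

**Theorem 2.1.** *The limit $\kappa=\lim_{R\to\infty}R^{-2}\log\Xi_{R\mathbb Z+iR\mathbb Z}$ exists, and $0<\kappa<\infty$. On both lattices,*
$$f(z)=f(0)+(A+o(1))\,z^{8/7}\qquad(z\downarrow0),$$
*where*
$$A_\square=\kappa\Big(\frac{\gamma^2}{2^{11/4}\pi}\Big)^{4/7},\qquad A_\triangle=12^{1/14}A_\square .$$

We recall some consequences of the Heilmann–Lieb theorem [1, 19]. The zeros $ix$ of $\mathrm M(G_n;z)$ are purely imaginary. The numbers $x$ have a limiting distribution $\nu$, and $f(z)=\frac12\int\log(z^2+x^2)\,d\nu(x)$. The density of holes is $p(z)=zf'(z)$. For $0<p<1$, the number of partial tilings of $G_n$ with a fraction $p$ of holes is $e^{(\mathcal S(p)+o(1))|G_n|}$, where $\mathcal S(p)=\inf_{z>0}(f(z)-p\log z)$.

**Corollary 2.2.** *On both lattices, as $z,p,x\downarrow0$,*
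$$p(z)\sim\frac87Az^{8/7},\qquad \mathcal S(p)=f(0)+\frac78\,p\log\frac{8eA}{7p}+o(p),\qquad \nu([-x,x])\sim\frac{2A}{\pi}\sin\Big(\frac{4\pi}7\Big)x^{8/7}.$$
*In particular,*
$$\mathcal S_\triangle(p)-f_\triangle(0)=\mathcal S_\square(p)-f_\square(0)+\frac{\log12}{16}\,p+o(p).$$

**Remark 2.3.** We do not evaluate $\kappa$. Non-rigorous formulas for the sine-Gordon model [10, 26] predict $\kappa\approx2.21$, and hence $A_\square\approx0.450$.

Section 3 describes both lattices by the same transfer operators, in the tradition of Lieb [24], and proves the key estimate (Lemma 3.6). Section 4 finds the limit of $\mathrm M(G;z)$ on tori whose size has order $z^{-4/7}$. Section 5 passes from these tori to the plane and proves Theorem 2.1.

## 3. Transfer operators

We begin with two inequalities for a finite bipartite graph $G$. The first is due to Csikvári [9], and the second comes from a standard switching argument.

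**Lemma 3.1 (Covering Lemma).** *If $G'$ is a twofold cover of $G$, then $\mathrm M(G';z)\le \mathrm M(G;z)^2$.*

*Proof.* A matching of $G'$ projects to a union of doubled edges, paths and even cycles, and this projection determines the number of holes. A doubled edge has one preimage, a path has two, and a cycle has at most two. In the trivial cover $G\sqcup G$, every even cycle has exactly two. ∎

If $\mathrm M(G)>0$, we write $\langle H\rangle=\mathrm M(G\setminus H)/\mathrm M(G)$ for a set $H$ of vertices.

**Lemma 3.2 (Switching Lemma).** *For distinct white vertices $x_i$ and distinct black vertices $y_i$,*
$$\langle x_1,\dots,x_n,y_1,\dots,y_n\rangle\le\sum_{\sigma\in S_n}\prod_i\langle x_i,y_{\sigma(i)}\rangle .$$

*Proof.* Let $H$ be the set of these $2n$ vertices. Superpose perfect matchings of $G\setminus H$ and of $G$. The path starting at $x_1$ has odd length, so it ends at some $y_j$. Exchanging the two matchings along this path is injective. Hence $\langle H\rangle\le\sum_j\langle x_1,y_j\rangle\langle H\setminus\{x_1,y_j\}\rangle$, and we conclude by induction. ∎

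We now cut each lattice by parallel *lines* $t\in\mathbb Z$, which carry *sites* $x\in\mathbb Z$. On the triangular lattice, the lines are the horizontal lattice lines and the sites are their unit segments. On the square lattice, the lines are the diagonals of cells in one direction and the sites are the cells. Put

| | $\rho$ | $\omega=1/(2\cos\frac{\pi\rho}2)$ | $v=\frac12\tan\frac{\pi\rho}2$ | distance $e$ between sites |
|---|---|---|---|---|
| squares | $1/2$ | $1/\sqrt2$ | $1/2$ | $\sqrt2$ |
| triangles | $2/3$ | $1$ | $\sqrt3/2$ | $1$ |

In units of $e$, and after a rotation, the site $(x,t)$ lies at $x-t/2+ivt$. We call a torus $\mathcal T$ *admissible* if its periods in these units are $L$ and $X+ivJ$, where $L,J>0$ and $X$ are multiples of $12$. Below, $c$ and $C$ are positive constants that do not depend on $L$.

Consider the space of functions on the subsets of $\mathbb Z/L$, whose elements we call particles. We use the following operators.

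- $\mathsf T$ moves every particle by $+1$.
- $\sigma^+_x$ and $\sigma_x^-$ add and remove a particle at $x$. They give $0$ when this is impossible.
- $U$ sums over all ways of moving each particle by $0$ or $+1$ without collisions.
- $U'$ does the same to the empty sites.

On the triangular lattice, record just above and just below each line the sites whose adjacent triangle is matched within its own row. Each row then acts by $U$. A hole below the site $x$ acts by $\sigma^+_x$, and a hole above it acts by $\sigma_x^-$. If both are present, they act by $\sigma_x^-\sigma_x^+$.

On the square lattice, a particle on an even line is a cell matched upward, and a particle on an odd line is a cell matched downward. The rows then act alternately by $U$ and $U'$. A hole acts by $\sigma_x^-$ on an even line and by $\sigma_x^+$ on an odd line.

Thus the two lattices differ only in that every second $U$ is replaced by $U'$. These operators commute, and this fact takes the place of the replacement of Aztec rectangles by half hexagons in [22].

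Put $\varphi(\theta)=\log(2\omega\cos\frac\theta2)$ and $\varphi_0=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}\varphi$. On states with $N$ particles, define the *row operators* to be $e^{-L\varphi_0}\omega^NU$ and, on the square lattice, $e^{-L\varphi_0}\omega^{L-N}U'$. The powers of $\omega$ give each tile the weight $\omega$. So, for a set $H$ of $n$ white and $n$ black cells,
$$\mathrm M(\mathcal T\setminus H)=\omega^ne^{|\mathcal T|f(0)}\,\mathrm{Tr}(H).\tag{3.1}$$
Here $\mathrm{Tr}(H)$ is the trace of the product of the $J$ row operators, with the $\sigma_x^\pm$ inserted at the holes, followed by $\mathsf T^{-X-J/2}$.

Let $P=\{k_1>\dots>k_N\}$ be a set of integers in $(-L,L]$, all congruent to $N-1$ modulo $2$. Write $P^c$ for its complement in that parity class, and $\Sigma P$ for the sum of its elements. The functions
$$\psi_P(x_1<\dots<x_N)=L^{-N/2}\det\big(e^{i\pi k_rx_s/L}\big),\qquad 0\le x_s<L,$$
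form an orthonormal basis. Define the *energy*
$$\mathcal E(P)=\sum_{k\in P,\ |k|>\rho L}(|k|-\rho L)+\sum_{k\in P^c,\ |k|<\rho L}(\rho L-|k|).$$
For every $\delta>0$, the sum $\sum_Pe^{-\delta\mathcal E(P)}$ is bounded uniformly in $L$.

The *sea* of size $N$ is $\{N-1,N-3,\dots,-N+1\}$. For integers $q,\ell$ and partitions $\lambda,\mu$, form $P(q,\ell,\lambda,\mu)$ as follows. Translate the sea of size $\rho L+q$ by $2\ell$. Then raise its $r$-th largest element by $2\lambda_r$ and lower its $r$-th smallest element by $2\mu_r$, for each $r$. For large $L$, the states of bounded energy are exactly those of this form with bounded parameters.

**Lemma 3.3.** *Each $\psi_P$ is an eigenvector of $\mathsf T$, with eigenvalue $e^{-i\pi\Sigma P/L}$, and of the row operators.*

*(a) The eigenvalue of a row operator has modulus at most $\exp((C-c\,\mathcal E(P))/L)$.*

*(b) Let $P=P(q,\ell,\lambda,\mu)$ with fixed parameters. Then $\Sigma P=2(\rho L\ell+q\ell+|\lambda|-|\mu|)$, and this eigenvalue is*
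$$\pm\, e^{-i\pi\Sigma P/(2L)}\exp\Big(-\frac{2\pi v}L\Big(\frac{q^2}4+\ell^2+|\lambda|+|\mu|-\frac1{12}\Big)+O(L^{-2})\Big).$$
*The sign is $+$ for $U$ and $(-1)^\ell$ for $U'$.*

*Proof.* By the parity condition, the determinant is unchanged when a particle is carried around the circle. It vanishes at collisions. This gives the eigenvalue of $\mathsf T$, and the eigenvalue $\prod_{k\in P}(1+e^{-i\pi k/L})$ of $U$.

By Jacobi's theorem on complementary minors, exchanging particles and empty sites sends $\psi_P$ to a multiple of the basis vector indexed by $L-P^c$ modulo $2L$. So $U'$ has the eigenvalue $\prod_{k\in P^c}(1-e^{i\pi k/L})$.

The phases in (b) can be read off from these products. The moduli follow from the midpoint rule, since $\varphi(\pm\pi\rho)=0$ and $\varphi'(\pi\rho)=-v$.

For (a), compare $P$ with a sea of energy $0$ in the same parity class. The function $\varphi$ is positive for $|\theta|<\pi\rho$ and negative beyond, and $|\varphi(\theta)|\ge c\,\big||\theta|-\pi\rho\big|$. The same argument applies to $U'$, with $\pi-\theta$ in place of $\theta$. ∎

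The operators $\sigma^\pm$ will converge to vertex operators. Let $s_{\lambda/\nu}(y)$ be the skew Schur function evaluated with all power sums equal to $y$. Define
$$V^+(\lambda',\lambda)=V^-(\lambda,\lambda')=\sum_\nu s_{\lambda'/\nu}(\tfrac12)\,s_{\lambda/\nu}(-\tfrac12).$$
Let $a_i$ and $b_i$ be the coefficients of $x^i$ in $(1-x)^{-1/2}$ and $(1-x)^{1/2}$.

**Lemma 3.4.** *(a) Let $\lambda,\lambda'$ have at most $m$ parts, and put $i_r=\lambda'_r+m-r$ and $j_r=\lambda_r+m-r$. Then*
$$V^+(\lambda',\lambda)=\det\Big(\frac{(i_r+\frac12)\,a_{i_r}a_{j_s}}{i_r-j_s+\frac12}\Big)_{r,s=1}^m .$$

*(b) Let $\epsilon_1,\dots,\epsilon_{2n}$ be signs of sum zero. Let $0<|\xi_j|<1$ and $\xi=\xi_1\cdots\xi_{2n}$. With $\lambda^0=\lambda^{2n}$,*
$$\sum_{\lambda^1,\dots,\lambda^{2n}}\prod_jV^{\epsilon_j}(\lambda^j,\lambda^{j-1})\,\xi_j^{|\lambda^j|}=\prod_{m\ge1}\frac1{1-\xi^m}\prod_{i<j}E(\xi_i\cdots\xi_{j-1})^{\epsilon_i\epsilon_j/4},$$
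*where $E(x)=(1-x)\prod_{m\ge1}(1-\xi^mx)(1-\xi^m/x)(1-\xi^m)^{-2}$. The sum converges absolutely.*

*Proof.* (a) By the Jacobi–Trudi and Cauchy–Binet formulas, $V^+(\lambda',\lambda)=\det(\sum_{k\ge0}a_{i_r-k}b_{j_s-k})$. Put $R(i,j)=(i+\frac12)a_ia_j/(i-j+\frac12)$. Then $R(i,j)-R(i-1,j-1)=-a_ia_j/(2j-1)=a_ib_j$, so the sums telescope.

(b) This is a case of the partition function of the periodic Schur process [3]. On symmetric functions,
$$V^\epsilon=\exp\Big(\frac\epsilon2\sum_m \frac{p_m}m\Big)\exp\Big(-\frac\epsilon2\sum_m\partial_{p_m}\Big).$$
Moving all derivations to the right produces the factors $(1-\xi_i\cdots\xi_{j-1})^{\epsilon_i\epsilon_j/4}$. The remaining trace factors over $m$, and is evaluated by
$$\operatorname{tr}\big(x^{p\partial_p}e^{\alpha p}e^{\beta\partial_p}\big)=(1-x)^{-1}e^{\alpha\beta x/(1-x)}.$$
This proves the identity for formal power series. For $n=1$ the coefficients are nonnegative, so the series converges. The Cauchy–Schwarz inequality then gives absolute convergence for all $n$. ∎

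For $|Q|=|P|+1$, put $F(P,Q)=\langle\psi_Q,\sigma_0^+\psi_P\rangle$. Write $[k]=\sin(\pi k/2L)$. Limits like the following one are familiar from the form factor approach to spin chains [21].

**Lemma 3.5.** *One can multiply the $\psi_P$ by phases, depending only on $|P|$, so that the following holds. For $P=P(q,\ell,\lambda,\mu)$ and $Q=P(q+1,\ell,\lambda',\mu')$ with fixed parameters,*
$$F(P,Q)=\gamma\Big(\frac{\sin\pi\rho}{\pi L}\Big)^{1/4}\big(V^+(\lambda',\lambda)V^+(\mu',\mu)+o(1)\big).$$

*Proof.* Write $P=\{k_1>\dots>k_N\}$ and $Q=\{l_1>\dots>l_{N+1}\}$. For odd $k$ we have $\sum_{x=1}^{L-1}e^{i\pi kx/L}=i\cot(\pi k/2L)$. By the Cauchy–Binet formula, $L^{N+1/2}F$ is a determinant with one column of ones and $N$ columns of these cotangents. Cauchy's determinant, in the variables $\tan(\pi k_s/2L)$ and $\tan(\pi l_r/2L)$, gives
$$F(P,Q)=\varepsilon_N\,L^{-N-1/2}\,\frac{\prod_{r<r'}[l_r-l_{r'}]\prod_{s<s'}[k_s-k_{s'}]}{\prod_{r,s}[l_r-k_s]},\tag{3.2}$$
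where $\varepsilon_N$ has modulus $1$ and depends only on $N$. The right side is unchanged when $P$ and $Q$ are translated together.

Let $F_N$ be the value at the seas of sizes $N$ and $N+1$, and choose the phases so that $F_N>0$. Then $F_0=L^{-1/2}$ and
$$\frac{F_N}{F_{N-1}}=\frac{[2N]\prod_{d<N}[2d]^2}{L\prod_{d\le N}[2d-1]^2}.$$
Write $\sin\pi u=\pi u\,e^{g(u)}$, where $g$ is smooth and even on $(-1,1)$. For $N\le 3L/4$, the ratio equals $N!(N-1)!/\Gamma(N+\frac12)^2$ times the exponential of
$$\sum_{d=1}^N\Big(g\big(\tfrac dL\big)+g\big(\tfrac{d-1}L\big)-2g\big(\tfrac{d-1/2}L\big)\Big)=\frac{g'(N/L)}{4L}+O(L^{-2}).$$
Multiplying these ratios, we obtain
$$F_N\sim\gamma\,(\sin\pi\rho/\pi L)^{1/4}\qquad\text{when }N/L\to\rho.\tag{3.3}$$

It remains to find $F(P,Q)/F_N$. Let $m$ bound the numbers of parts of the four partitions. Only the $m$ largest and the $m$ smallest elements of each set move. The factors in (3.2) that join the two ends contribute $1+o(1)$ to the ratio.

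At the upper end, use the coordinates $i_r,j_s$ of Lemma 3.4(a). The factors among the moving elements tend, up to a common scale, to the Cauchy determinant $\det(1/(i_r-j_s+\frac12))$. The factors joining a moving element to the fixed ones telescope. Raising $i$ by $1$ multiplies them by $(2i+3)/(2i+2)+o(1)$, and raising $j$ by $1$ multiplies them by $(2j+1)/(2j+2)+o(1)$. These are the ratios of consecutive terms of $(i+\frac12)a_i$ and of $a_j$.

So the upper end contributes $V^+(\lambda',\lambda)$. By symmetry, the lower end contributes $V^+(\mu',\mu)$. ∎

The key lemma controls all the matrix elements at once.

**Lemma 3.6.** *(a) Fix $0<\delta\le1$. For large $L$ and $L^{-2/3}\le s\le\delta$,*
$$\sum_{P,Q}|F(P,Q)|^2e^{-s\mathcal E(P)-\delta\mathcal E(Q)}\le C(sL)^{-1/2}.$$
*The same bound holds with $s$ and $\delta$ exchanged on the left.*

*(b) Let $P=P(q,\ell,\lambda,\mu)$ and $Q=P(q+1,\ell',\lambda',\mu')$ have fixed parameters, with $\ell\ne\ell'$. Then $F(P,Q)=O(L^{-5/4})$.*

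*Proof.* Take $N\in\{\rho L-1,\rho L\}$, and consider the pairs with $|P|\equiv N\pmod 2$. Let $P_0$ and $Q_0$ be the seas of sizes $N$ and $N+1$.

*Step 1: a determinant.* Identify $k$ with the point $e^{i\pi k/L}$. The distances from a point to the other points of its parity class have product $L$. Its distances to the points of the other class have product $2$. Hence (3.2) becomes
$$|F(P,Q)|=\tfrac12L^{-(L+1)/2}|\Delta(S)|,\qquad S=Q\cup P^c,$$
where $\Delta$ is the Vandermonde product and $|S|=L+1$.

Put $S_0=Q_0\cup P_0^c$, $\mathsf A=S\setminus S_0$ and $\mathsf B=S_0\setminus S$. Let $W$ be the monic polynomial with root set $S_0$. By Lagrange interpolation, $\Delta(S)/\Delta(S_0)$ is, up to sign, the determinant of $W(a)/(W'(b)(a-b))$, with $a\in\mathsf A$ and $b\in\mathsf B$ regarded as points of the circle.

The *ends* $\pm(N+\frac12)$ cut the circle into two arcs. For $|k|>N$, let $Y(k)$ be the product of the distances from $k$ to $Q_0$, divided by the product of its distances to $P_0$. For $|k|\le N$, use $P_0^c$ and $Q_0^c$ in place of $Q_0$ and $P_0$. Then $|W(a)|=2Y(a)$ and $|W'(b)|=LY(b)$. Phases that depend on a single point do not affect the modulus of a determinant, so
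$$|F(P,Q)|=F_N\,|\det K_{\mathsf A,\mathsf B}|,\qquad K(a,b)=\frac{Y(a)}{L\,Y(b)\,[a-b]}.\tag{3.4}$$

*Step 2: the entries.* Let $d-\frac12\le d'-\frac12$ be the distances from $k$ to the two ends along its arc. We write $d=d_k$, and we assign $k$ to the nearer end. Then
$$Y(k)^2=4[d][d']\prod_{m=d+1,\,d+3,\,\dots,\,2L-d'-1}\Big(1-\frac{[1]^2}{[m]^2}\Big).$$
We have $[1]^2/[m]^2=m^{-2}+(2L-m)^{-2}+O(L^{-2})$. Also $d'\ge cL$ and $[d']=\sin(\pi N/L)\,e^{O(d/L)}$. Therefore
$$Y(k)=c_L\,y(d)\,e^{O(d/L)},\qquad y(d)^2=d\prod_{j\ge0}\big(1-(d+2j+1)^{-2}\big)\asymp d,$$
where $c_L$ does not depend on $k$.

Write $k=\pm(N+\frac12+u_k)$ according to the end, so that $d_k=|u_k|+\frac12$. For two points at the same end, put
$$K_\infty(a,b)=\frac{2\,y(d_a)}{\pi\, y(d_b)\,(u_a-u_b)}.$$
Up to factors $e^{O(d_k/L)}$ on its rows and columns, $K$ equals $K_\infty\oplus(-K_\infty)+K'$, where
$$|K'(a,b)|\le\frac CL\Big(\frac{d_a}{d_b}\Big)^{1/2}\exp\Big(\frac{C(d_a+d_b)\log L}L\Big).\tag{3.5}$$
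Indeed, at the same end $1/[a-b]-2L/(\pi(a-b))$ is bounded. At opposite ends $1/[a-b]$ is bounded unless $d_a+d_b\ge cL$, and it is always $O(L)$.

In case (b), the sets $\mathsf A$ and $\mathsf B$ have different numbers of points at the upper end. So every term of the determinant contains an entry joining the two ends, which is $O(1/L)$. The other entries are bounded. With (3.3), this proves (b).

*Step 3: removing $K'$.* Let $s_k\in\{s,\delta\}$ be the coefficient attached to the parity class of $k$. A point $k\in\mathsf A\cup\mathsf B$ contributes at least $d_k-1$ to the energy, and only four points have $d_k=1$. So the exponential in (a) is at most $C\prod_{k\in\mathsf A\cup\mathsf B}e^{-s_kd_k/2}$.

For any matrix $Z$, the squared moduli of all its minors add up to $\det(I+Z^*Z)$. Moreover,
$$\det\big(I+(Z+Z')^*(Z+Z')\big)\le e^{2\|Z'\|_1}\det(I+Z^*Z),\tag{3.6}$$
where $\|\cdot\|_1$ is the trace norm. To see this, write
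$$\begin{pmatrix}I\\Z+Z'\end{pmatrix}=\begin{pmatrix}I&0\\Z'&I\end{pmatrix}\begin{pmatrix}I\\Z\end{pmatrix},$$
and note that every exterior power of the square matrix has norm at most $e^{\|Z'\|_1}$.

Let $Z$ and $Z'$ be the matrices $K_\infty\oplus(-K_\infty)$ and $K'$, with each row or column $k$ multiplied by $e^{-s_kd_k/5}$. Since $s\ge L^{-2/3}$, the gap between $\frac14$ and $\frac15$ absorbs the factors $e^{O(d_k/L)}$. Hence our sum is at most $CF_N^2$ times the left side of (3.6).

The trace norm is at most the sum of the Euclidean norms of the columns. So (3.5) gives
$$\|Z'\|_1\le\frac CL\Big(\sum_{d\ge1}d\,e^{-sd/3}\Big)^{1/2}\sum_{d\ge1}d^{-1/2}e^{-sd/6}\le\frac C{Ls^{3/2}}\le C .$$

*Step 4: the two blocks.* A minor of $K_\infty$ corresponds to a finite change of $S_0$ at one end. Such a change adds the same number $m\in\mathbb Z$ of points to $P_0$ and to $Q_0$, and then displaces the points by partitions $\lambda$ and $\lambda'$.

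The proof of Lemma 3.5 uses only the product (3.2), which is invariant under translation, and $F_{N+m}/F_N\to1$. Letting $L\to\infty$ in (3.4), we see that the minor is $\pm V^+(\lambda',\lambda)$.

The sum of $d_k$ over the changed points is at least $2|\lambda|+m^2$ in the class of $P$, and at least $2|\lambda'|+m^2$ in the class of $Q$. Hence each block contributes to $\det(I+Z^*Z)$ a factor of at most
$$\sum_me^{-2\delta m^2/5}\sum_{\lambda,\lambda'}V^+(\lambda',\lambda)^2\xi_1^{|\lambda'|}\xi_2^{|\lambda|},\qquad\{\xi_1,\xi_2\}=\{e^{-4s/5},e^{-4\delta/5}\}.$$
By Lemma 3.4(b) with $n=1$, this is at most $Cs^{-1/4}$. Since $F_N^2\le CL^{-1/2}$, part (a) follows. ∎

## 4. Weighted tori

Let $\varrho$ be the number of cells per unit area, so that $\varrho_\square=1$ and $\varrho_\triangle=4/\sqrt3$. Define
$$\alpha=\frac{\omega\,\gamma^2\sqrt{e\sin\pi\rho}}{\pi\sqrt2},\qquad h=\Big(\frac{\varrho\sqrt\alpha}2\,z\Big)^{4/7},\tag{4.1}$$
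where $e$ is the distance between sites.

**Theorem 4.1.** *Let $z\to0$, and let $\mathcal T$ run through admissible tori with $(X+ivJ)/L\to\tau$, where $\operatorname{Im}\tau>0$. Assume that the two periods of $\mathcal T$, multiplied by $h$, converge to a basis of a lattice $\Lambda$. Then $\Xi_\Lambda<\infty$, and*
$$\log \mathrm M(\mathcal T;z)=|\mathcal T|f(0)+c(\tau)+\log\Xi_\Lambda+o(1),$$
*where $c(\tau)$ depends only on $\tau$.*

*Proof. Step 1: holes on distant lines.* Fix $n$ and $\eta>0$. Take $2n$ holes whose lines are at least $\eta L$ apart on the torus, and list them in the order of their lines. Let $\epsilon_j$ be the sign of the operator $\sigma^\pm$ at the $j$-th hole. Assume that the positions $(x_j-t_j/2+ivt_j)/L$ converge to points $w_j$, and put $w_{2n+1}=w_1+\tau$.

Write $\sigma_x^\pm=\mathsf T^x\sigma_0^\pm\mathsf T^{-x}$, and expand $\mathrm{Tr}(H)$ over the states $P_1,\dots,P_{2n}$ between consecutive holes. By Lemma 3.3(a), the eigenvalues attached to $P_j$ have a product of modulus at most $Ce^{-\delta\mathcal E(P_j)}$, for some $\delta>0$.

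By Lemma 3.6(a), the matrix $|F(P,Q)|e^{-\delta(\mathcal E(P)+\mathcal E(Q))/4}$ has Hilbert–Schmidt norm $O(L^{-1/4})$. So the terms in which some $\mathcal E(P_j)$ exceeds $K$ contribute $O(e^{-\delta K/2}L^{-n/2})$ in total. We may therefore take the limit term by term. For $n=0$ this is justified by the bound on $\sum_Pe^{-\delta\mathcal E(P)}$.

By Lemma 3.6(b), only terms with a common value of $\ell$ survive. Then $P_j=P(q_j,\ell,\lambda^j,\mu^j)$ with $q_j=q+\epsilon_1+\dots+\epsilon_j$. The rapidly oscillating phases in Lemma 3.3(b) multiply to $e^{2\pi i\rho\ell X}$, times $(-1)^{\ell J/2}$ on the square lattice. This product is $1$ because the torus is admissible. Lemma 3.5 now gives
$$L^{n/2}\,\mathrm{Tr}(H)\to\Big(\gamma^2\sqrt{\sin\pi\rho/\pi}\Big)^ne^{\pi\operatorname{Im}\tau/6}\,|\chi|^2\,\mathcal Z .$$
Here $\chi$ is the sum in Lemma 3.4(b), with $\xi_j=e^{2\pi i(w_{j+1}-w_j)}$ and $\xi=e^{2\pi i\tau}$. The other factor is
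$$\mathcal Z=\sum_{q,\ell}\prod_j\exp\Big(2\pi i\ell q_j\operatorname{Re}(w_{j+1}-w_j)-2\pi\Big(\frac{q_j^2}4+\ell^2\Big)\operatorname{Im}(w_{j+1}-w_j)\Big).$$

To evaluate $\mathcal Z$, put $u=\sum_j\epsilon_jw_j$, $y_{ij}=\operatorname{Im}(w_j-w_i)$ and $y=\operatorname{Im}\tau$. Since the charges add up to zero,
$$\sum_jq_j(w_{j+1}-w_j)=q\tau-u,\qquad(\operatorname{Im}u)^2=-\sum_{i<j}\epsilon_i\epsilon_jy_{ij}^2,$$
$$\sum_jq_j^2\operatorname{Im}(w_{j+1}-w_j)=q^2y-2q\operatorname{Im}u-\sum_{i<j}\epsilon_i\epsilon_jy_{ij}.$$
Poisson summation in $\ell$ then gives, with $\Lambda_0=\mathbb Z+\tau\mathbb Z$,
$$\mathcal Z=(2y)^{-1/2}\,\Theta_{\Lambda_0}(u)\prod_{i<j}\big(e^{\pi y_{ij}-\pi y_{ij}^2/y}\big)^{\epsilon_i\epsilon_j/2}.$$
On the other hand, the product formula for the theta function says that
$$2\pi D_{\Lambda_0}(w_j-w_i)=|E(e^{2\pi i(w_j-w_i)})|\,e^{\pi y_{ij}-\pi y_{ij}^2/y}.$$
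Since $\sum_{i<j}\epsilon_i\epsilon_j=-n$, we conclude that
$$L^{n/2}\,\mathrm{Tr}(H)\to e^{c(\tau)}\Big(\frac{\gamma^2\sqrt{\sin\pi\rho}}{\pi\sqrt2}\Big)^nB_{\Lambda_0}(w,\epsilon),\qquad e^{c(\tau)}=\frac{e^{\pi y/6}\,\Theta_{\Lambda_0}(0)}{\sqrt{2y}\,\prod_m|1-\xi^m|^2}.$$

The case $n=0$, together with (3.1), gives
$$\log \mathrm M(\mathcal T)=|\mathcal T|f(0)+c(\tau)+o(1).\tag{4.2}$$
The function $B$ is invariant under rotations, and $B_{r\Lambda}(rw,\epsilon)=r^{-n/2}B_\Lambda(w,\epsilon)$. Hence, if $w$ now denotes the Euclidean positions of the holes multiplied by $h$,
$$\langle H\rangle=(1+o(1))\,(\alpha\sqrt h)^nB_\Lambda(w,\epsilon).\tag{4.3}$$
This holds along every convergent sequence of positions, so it holds uniformly for fixed $n$ and $\eta$.

*Step 2: two holes on close lines.* Let $x$ and $x'$ have opposite colors, and let their lines be at distance $t\le J/2$ on the torus. By (3.1), (4.2) and Lemma 3.3(a),
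$$\langle x,x'\rangle\le C\sum_{P,Q}|F(P,Q)|^2\big(e^{-ct\mathcal E(P)/L-c\,\mathcal E(Q)}+e^{-c\,\mathcal E(P)-ct\mathcal E(Q)/L}\big).$$
This is always bounded, because $\sigma_0^+$ has norm $1$. For $t\ge CL^{1/3}$ it is at most $Ct^{-1/2}$, by Lemma 3.6(a). Since $z^2\asymp L^{-7/2}$, we obtain
$$z^2\sum_{x,x'}\langle x,x'\rangle\le C,\qquad z^2\sum_{x,x':\ t\le\eta L}\langle x,x'\rangle\le C(\eta^{1/2}+L^{-1/6}).\tag{4.4}$$

*Step 3: summation.* We have $\mathrm M(\mathcal T;z)/\mathrm M(\mathcal T)=\sum_nI_n$, where $I_n$ is the sum of $z^{2n}\langle H\rangle$ over all sets of $n$ white and $n$ black cells. Lemma 3.2 and (4.4) give $I_n\le C^n/n!$. So it is enough to find the limit of each $I_n$.

Consider the sets $H$ in which two holes lie on lines less than $\eta L$ apart, and apply Lemma 3.2 again. If these two holes occur in the same factor, we use the second bound in (4.4). If they occur in different factors, translation invariance of the pair correlation gains a factor $O(\eta)$. So such sets contribute $O(\eta^{1/2}+L^{-1/6})$.

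For the other sets we use (4.3). After rescaling by $h$, each color has $\varrho/(2h^2)$ cells per unit area. By (4.1),
$$z^2\,(\varrho/2h^2)^2\,\alpha\sqrt h=1.$$
The contribution of these sets is therefore a Riemann sum for $n!^{-2}\int B_\Lambda$, restricted to points on distant lines. Letting $\eta\to0$, we get $I_n\to n!^{-2}\int B_\Lambda$ by monotone convergence. The theorem now follows from (4.2). ∎

## 5. Proof of Theorem 2.1

Theorem 4.1 lets the torus grow while $z$ tends to $0$, whereas $f(z)$ is defined by taking the infinite-volume limit first. We close this gap by bounding $f(z)$ on both sides in terms of finite tori, uniformly in $z$. The transfer matrix inequalities we use are of the kind found in [5, 14].

In this section lengths are Euclidean, and the horizontal direction is that of a lattice line. Consecutive horizontal lattice lines are at distance $r$, where $r_\square=1$ and $r_\triangle=\sqrt3/2$.

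For $W\in2\mathbb Z$ and $H\in2r\mathbb Z$, let $f(W,H)=|\mathcal T|^{-1}\log\mathrm M(\mathcal T;z)$, where $\mathcal T$ has periods $(W,0)$ and $(0,H)$. The limits $f(W,\infty)$ and $f(\infty,H)$ are free energies of cylinders. By the bound on deleting an edge, they do not depend on how the cylinder is closed up, and they tend to $f(z)$ as the circumference grows.

**Lemma 5.1.** *If $W$ is a multiple of $4$, then for all $H$ and $W'$,*
$$4f(W,2H)-2f(W,H)-f(W',rW/2)\le f(z)\le f(W,H).$$
*On the square lattice, $f(W,H)$ is nonincreasing in each argument.*

*Proof.* Doubling a period gives a twofold cover. So Lemma 3.1 gives the upper bound, and also
$$f(\infty,H)\le f(W',H).\tag{5.1}$$

Let $\mathsf M$ be the transfer matrix, with holes, of the row between two consecutive lattice lines. Its states are the sets of tiles that cross these lines. The next row is the mirror image of this one. Hence $\mathrm M(\mathcal T;z)=\operatorname{tr}\mathsf R^m$, where $\mathsf R=\mathsf M^{T}\mathsf M$ is positive semidefinite and $m=H/2r$. Since $(\operatorname{tr}\mathsf R^m)^{1/m}$ is nonincreasing in $m$, the last claim follows by symmetry.

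The inequality $\operatorname{tr}\mathsf R^{2m}\le\|\mathsf R\|^m\operatorname{tr}\mathsf R^m$ says that
$$2f(W,2H)-f(W,H)\le f(W,\infty).\tag{5.2}$$
Let $W\to\infty$ in (5.2), and then take $H=rW/2$ with the original $W$. We get
$$2f(\infty,rW)-f(\infty,rW/2)\le f(z).\tag{5.3}$$

Inserting a horizontal shift into the trace cannot increase it. So every cylinder with a period $(x,rW)$ has free energy at most $f(\infty,rW)$. Take $x=0$ on the square lattice and $x=W/2$ on the triangular lattice. This period has length $W$ and points along a lattice line. By rotational symmetry,
$$f(W,\infty)\le f(\infty,rW).\tag{5.4}$$
Combining (5.1)–(5.4) gives the lower bound. ∎

*Proof of Theorem 2.1.* For $j=1,2$, put
$$\Phi_j(R)=(jR^2)^{-1}\log\Xi_{R\mathbb Z+ijR\mathbb Z}.$$
Fix $R$. As $z\to0$, choose multiples $W$ of $48$ with $hW\to R$.

On the square lattice, take $H=W$ and $W'=W/2$. The three tori in Lemma 5.1 are admissible. Indeed, the $W\times W$ torus has $(L,X,J)=(W,W/2,W)$, and the $W\times2W$ torus has $(L,X,J)=(2W,-W/2,W)$.

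On the triangular lattice, take $H\in12r\mathbb Z$ and $W'\in12\mathbb Z$ with $H\sim W$ and $W'\sim rW/2$. The three tori are then admissible with $X=0$.

In both cases, Theorem 4.1 gives
$$\lim_{z\to0}\varrho h^{-2}\big(f(W,jH)-f(0)\big)=\Phi_j(R)+O(R^{-2}),\tag{5.5}$$
with an absolute constant in the error term. The same holds for the third torus, with $\Phi_1(rR/2)$ on the right.

By (5.5) and the monotonicity on the square lattice, $\Phi_1(R')\le\Phi_1(R)+O(R^{-2})$ for $R'\ge R$. In the same way, $\Phi_2(R)$ lies between $\Phi_1(2R)$ and $\Phi_1(R)$, up to $O(R^{-2})$. Since $\Phi_1\ge0$, both functions converge to the same finite limit $\kappa$ as $R\to\infty$.

Lemma 5.1 and (5.5) show that every limit point of $\varrho h^{-2}(f(z)-f(0))$ lies between
$$4\Phi_2(R)-2\Phi_1(R)-\Phi_1(rR/2)-O(R^{-2})\quad\text{and}\quad\Phi_1(R)+O(R^{-2}).$$
Both bounds tend to $\kappa$ as $R\to\infty$. By (4.1), therefore,
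$$f(z)-f(0)=(A+o(1))z^{8/7},\qquad A=\kappa\,\varrho^{1/7}(\alpha/4)^{4/7}.$$
We have
$$\alpha_\square=2^{-1/4}\frac{\gamma^2}{\pi\sqrt2},\qquad\alpha_\triangle=(3/4)^{1/4}\frac{\gamma^2}{\pi\sqrt2}.$$
This gives the stated value of $A_\square$, and $A_\triangle/A_\square=(4/\sqrt3)^{1/7}(3/2)^{1/7}=12^{1/14}$.

It remains to show that $\kappa>0$. Divide the square torus of side $R=kl$ into $k^2$ squares of side $l$. In $\Xi$, keep only the configurations with exactly one charge of each sign in each square. By scale invariance, $\Theta_\Lambda(u)/\Theta_\Lambda(0)\ge c$ and $D_\Lambda(w)\le C|w|$, with absolute constants.

Apply Jensen's inequality to the remaining product, with each charge uniform in its square. The logarithmic interactions between two different squares have mean zero, by the symmetry between the two signs. Each pair inside a square contributes a factor of at least $(Cl)^{-1/2}$. Hence
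$$\Xi\ge c\,\big(l^{4}(Cl)^{-1/2}\big)^{k^2},\qquad\text{so}\qquad\kappa\ge l^{-2}\log\big(C^{-1/2}l^{7/2}\big).$$
The last expression is positive for large $l$. ∎

*Proof of Corollary 2.2.* Since $f$ is convex in $\log z$, for every $\theta>1$ we have
$$f(z)-f(z/\theta)\le p(z)\log\theta\le f(\theta z)-f(z).$$
Letting $z\to0$ and then $\theta\to1$ gives $p(z)\sim\frac87Az^{8/7}$.

The infimum defining $\mathcal S(p)$ is attained where $p(z)=p$. At that point, $f(z)-f(0)=\frac78p+o(p)$ and $-\log z=\frac78\log(8A/7p)+o(1)$. This gives the formula for $\mathcal S$. The comparison between the two lattices then follows from $A_\triangle=12^{1/14}A_\square$.

Finally,
$$\int\frac{d\nu(x)}{z^2+x^2}=\frac{p(z)}{z^2}\sim\frac87A\,(z^2)^{4/7-1}.$$
Karamata's Tauberian theorem for Stieltjes transforms [2, §1.7] says that, for a positive measure $\mu$ on $[0,\infty)$ and $0<\beta<1$, the relation $\int d\mu(y)/(s+y)\sim Ks^{\beta-1}$ as $s\downarrow0$ implies $\mu([0,y])\sim K\frac{\sin\pi\beta}{\pi\beta}y^\beta$ as $y\downarrow0$. We apply it to the distribution of $x^2$, with $\beta=4/7$. ∎
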